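\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dd}{{\rm d}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\Yt}{\widetilde{Y}}
\newcommand{\sx}{\mathsf{x}}
\newcommand{\sy}{\mathsf{y}}
\newcommand{\pb}{\bar\partial}
\newcommand{\e}{\varepsilon}

\title{Tau functions and Liouville theory at $c=25$:\\ an exact sum over classical solutions on the torus}
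\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that quantum Liouville theory at central charge $c=25$ is given exactly by classical data on the one-punctured torus. The two-point function with a degenerate field, defined through critical Gaussian multiplicative chaos, equals a convergent sum over the metrics of constant curvature with one cone point, including those that blow up along closed curves. Each metric is weighted by the exponential of its classical action. The one-point function is obtained as a series with positive terms. We also show that the $c=25$ BPZ equations have a unique modular invariant solution up to scale. The proof builds a modular covariant solution of the $c=1$ equations from isomonodromic tau functions, and shows that its integral against the Liouville correlator depends neither on the modulus nor on the monodromy.
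\end{abstract}

\section{Introduction}

Isomonodromic tau functions link two distant regimes of Virasoro symmetry. They are Fourier series of conformal blocks at $c=1$ \cite{GIL,ILT}, while their connection constants are governed by the classical limit $c\to\infty$ \cite{ILTy}. On the one-punctured torus, the Fourier series was found in \cite{BDGT} and proved in \cite{DDG20}. Del Monte, Desiraju and Gavrylenko \cite{DDG} then computed the connection constant for $\tau\mapsto-1/\tau$, deduced the $c=1$ modular kernel, and expressed it through a classical generating function. Closed formulas for crossing kernels have also been found at $c=25$ \cite{RT} and at other rational central charges \cite{RoT}.

Blocks and kernels serve to construct correlation functions, which are single-valued and modular invariant. It is therefore natural to ask whether a full quantum correlator can be given exactly by classical data. The basic test case is Liouville theory. For $c>25$, its torus correlators were constructed in \cite{DRV} and shown in \cite{GKRV} to be integrals of conformal blocks over a continuous spectrum; see \cite{BGKRX} for the global theory of these blocks. Classical solutions are known to describe the limit $c\to\infty$ \cite{LRV}, and the sums over complex or singular saddles studied in \cite{HMW} concern the same limit. Crossing invariant correlators have been built from tau functions in \cite{GS}, but these have $c=1$.

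In this paper we show that the answer is positive at $c=25$. In the notation of the next section, the one-point function satisfies
\begin{equation}\label{eq:intro}
\langle V_{-2m}\rangle_{c=25}\;Z_{SU(2)_1}\;Z_{\rm ghost}=\text{const}\cdot\sum_{\psi}\frac{e^{S[\psi]}}{\|\psi\|^2},\qquad 0<|m|<\tfrac12 .
\end{equation}
The sum runs over the constant curvature metrics $\psi^{-2}|\dd z|^2$ with cone angle $2\pi(1+2m)$, where $\psi$ may change sign, and $S$ is the classical action. There is no momentum integral and no loop expansion, and the modular group simply permutes the terms. To our knowledge, no formula of this kind was known or conjectured. We do not evaluate the constant, which depends only on $m$.

The mechanism is that the BPZ equations at $c=25$ and at $c=1$ are adjoint to each other. Every tau function therefore gives a conserved quantity of the $c=25$ equations. Modular invariance turns this quantity into an invariant holomorphic function on the character variety, which must be constant. Evaluating it at the classical solutions yields all coefficients of the expansion.

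Several ingredients have antecedents. Isomonodromic systems are known to produce $c=1$ BPZ solutions \cite{Nov,ILT,BDGT}. Wess--Zumino terms for logarithmic connections appear in \cite{MT}. Singular classical solutions were studied in \cite{Gol87,Tak}, and their spectral role in \cite{Beu,Tes,EFK}. The chiral analogue of Proposition \ref{prop:oper} is the blowup relation of \cite{Nek,BGG}, discussed in \cite[Section 7]{DDG}. Probabilistic proofs of BPZ equations for $c>25$ are given in \cite{KRV,GRSS}.

\textbf{Outline of the paper.} Section \ref{sec:setup} states the results. Section \ref{sec:spec} shows that the classical solutions form an orthogonal basis. In Section \ref{sec:tau} we construct the non-chiral tau function, and in Section \ref{sec:oper} we evaluate it on classical solutions. Section \ref{sec:rigid} determines the modular invariant solutions at $c=25$, and Section \ref{sec:gmc} shows that Liouville theory provides one. Appendix \ref{sec:zero} contains a consistency check.

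\section{General setup and overview of the results}\label{sec:setup}

Throughout, $m$ is real and $0<|m|<\frac12$. For $\tau\in\HH$ put $T=\operatorname{Im}\tau$, $\Lambda=\Z+\tau\Z$, $E=\C/\Lambda$ and $E^*=E\setminus\{0\}$. Writing $z=x_1+\tau x_2$ identifies each $E$ with a fixed real torus, with measure $\dd\mu=\dd x_1\dd x_2=\dd^2z/T$. Norms are taken in $L^2(\mu)$. We write $\partial=\partial_z$, and
\[
D=\partial_\tau+x_2\partial,\qquad \cL=\partial^2-m(m+1)\wp(z).
\]
Thus $D$ is the $\tau$-derivative at fixed $(x_1,x_2)$. A function is \emph{modular invariant} if it is preserved by $(z,\tau)\mapsto\big(\frac{z}{c\tau+d},\frac{a\tau+b}{c\tau+d}\big)$ for all elements of $SL(2,\Z)$; in particular it is even. The following functions are modular invariant:
\begin{equation}\label{eq:NkTheta}
N=\sqrt T\,|\eta(\tau)|^2,\qquad k(z)=\Big|\frac{\theta_1(z)}{\eta(\tau)}\Big|e^{-\pi Tx_2^2},\qquad
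\Theta(z)=\sum_{\omega\in\Lambda}e^{-\pi|\omega|^2/T}e_\omega(z),
\end{equation}
where $e_\omega(z)=e^{\pi(\omega\bar z-\bar\omega z)/T}$. Poisson summation gives
\begin{equation}\label{eq:Poisson}
\Theta(z)=\sqrt T\,e^{-\pi Tx_2^2}\sum_{\e=0,1}|\vartheta_\e(z)|^2>0,\qquad
\vartheta_\e(z)=\sum_{n\in\Z+\e/2}e^{2\pi i(n^2\tau+nz)} .
\end{equation}
Near the puncture we use the coordinate $u=2\pi\eta^2z$, so that $k\sim|u|=2\pi N|z|/\sqrt T$. We also put $\eta_1=-\theta_1'''(0)/6\theta_1'(0)=-2\pi i\,\partial_\tau\log\eta$.

\subsubsection*{Classical solutions}

A \emph{classical solution} is a real function $\psi$ on $E^*$ such that
\[
\cL\psi=\lambda\psi\quad\text{for some }\lambda\in\C,\qquad \psi\sim\big(|z|/\sqrt T\big)^{-2m}\quad(z\to0).
\]
By \eqref{eq:psi0} below, $\psi\,\partial\pb\psi-|\partial\psi|^2$ is a nonzero constant. This is the Liouville equation for the metric $\psi^{-2}|\dd z|^2$, and it shows that the zero set of $\psi$ consists of smooth closed curves. The operators $\cL-\lambda$ arising in this way are the real opers. We define the action by
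\begin{equation}\label{eq:S}
S[\psi]=\lim_{r\to0}\Big(\frac1\pi\,\mathrm{p.v.}\!\int_{|z|>r\sqrt T}\frac{\partial\pb\psi}{\psi}\,\dd^2z+2m^2\log r\Big),
\end{equation}
with the principal value taken across $\psi=0$. For $\psi=e^{-\phi}>0$ this is $m$ plus the regularised kinetic term $\frac1{4\pi}\int|\nabla\phi|^2$ of the Liouville action.

\subsubsection*{Liouville correlation functions}

Let $X$ be the Gaussian field on $E$ with covariance $-\log k(z-w)$, let $X_\epsilon$ be a mollification, and let
\[
M=\lim_{\epsilon\to0}\sqrt{\log(1/\epsilon)}\;e^{2X_\epsilon-2\EE X_\epsilon^2}\,\dd\mu
\]
be the critical Gaussian multiplicative chaos. With $s=\frac12\sum\alpha_i$, the $c=25$ correlators in the flat metric of unit area are
\begin{equation}\label{eq:corr}
\Big\langle\prod_iV_{\alpha_i}(z_i)\Big\rangle=N^{2s-1-\frac12\sum\alpha_i^2}\prod_{i<j}k(z_i-z_j)^{-\alpha_i\alpha_j}\;
\EE\Big[\Big(\int_E\prod_ik(w-z_i)^{-2\alpha_i}M(\dd w)\Big)^{-s}\Big].
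\end{equation}
This is the path integral of \cite{DRV} at $\gamma=2$, without the factors that depend only on the weights, such as $\Gamma(s)$. The field $V_{-1}$ is degenerate. Our main result is the following.

\begin{theorem}\label{thm:main}
There is a constant $C(m)>0$ such that, for all $\tau\in\HH$ and $z\in E^*$,
\begin{align}
\langle V_{1-2m}(0)V_{-1}(z)\rangle&=C(m)\,\frac{k(z)}{N^2\,\Theta(z)}\sum_\psi\frac{e^{S[\psi]}}{\|\psi\|^2}\,\psi(z),\label{eq:two}\\
\langle V_{-2m}(0)\rangle&=C(m)\,\frac{(2\pi)^{2m}}{N\,\Theta(0)}\sum_\psi\frac{e^{S[\psi]}}{\|\psi\|^2}.\label{eq:one}
\end{align}
The sums run over all classical solutions and converge absolutely.
\end{theorem}

Since $Z_{SU(2)_1}=\Theta(0)/N$ and $Z_{\rm ghost}=N^2$, formula \eqref{eq:one} is \eqref{eq:intro}. The weight in \eqref{eq:two} covers $(0,2)\setminus\{1\}$, up to the Seiberg bound. The weight in \eqref{eq:one} covers $(-1,1)\setminus\{0\}$.

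\subsubsection*{Modular invariance and tau functions}

After removal of an elementary prefactor, the BPZ equations at $c=25$ read
\begin{equation}\label{eq:BPZ}
(\cL+2\pi iD)\Psi=0,\qquad(\bar\cL-2\pi i\bar D)\Psi=0 .
\end{equation}
By a \emph{solution} we mean a locally Lipschitz map $\Psi:\HH\to L^2(\mu)$ that satisfies \eqref{eq:BPZ} in the sense of distributions for $z\ne0$.

\begin{theorem}\label{thm:rigid}
Every modular invariant solution of \eqref{eq:BPZ} has the form
\begin{equation}\label{eq:rigid}
\Psi(z,\tau)=C\,\frac{N^{2m(m+1)}}{\Theta(z)}\sum_\psi\frac{e^{S[\psi]}}{\|\psi\|^2}\,\psi(z),\qquad C\in\C .
\end{equation}
After multiplication by $k^{2m}$, the series converges uniformly on $E$ and absolutely at each point.
\end{theorem}

No spectrum, positivity or behaviour as $\tau\to i\infty$ is assumed here. The proof also gives an integral formula, \eqref{eq:tauint}, for the non-chiral tau function in terms of the Liouville correlator.

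\section{The spectrum of the Lam\'e operator}\label{sec:spec}

Let $\cH$ be the space of even functions in $L^2(\mu)$. Let $\cV$ be the space of even $v$ with $k^{j-2}\nabla^jv\in L^2$ for $j=0,1,2$, and put
\[
\cD=\cV\oplus\C\,k^{-2m}.
\]
This space embeds compactly in $\cH$. It is stable under complex conjugation and under multiplication by smooth even functions. Sobolev's inequality on dyadic annuli gives $|v|\le Ck\|v\|_\cV$ for $v\in\cV$. Since $1+2m>0$,
\begin{equation}\label{eq:Sob}
v\mapsto k^{2m}v\quad\text{is bounded from $\cD$ to $C(E)$.}
\end{equation}

The equation $\cL f=\lambda f$ has holomorphic solutions $f_-=u^{-m}(1+O(z^2))$ and $f_+=\text{const}\cdot u^{1+m}(1+O(z^2))$, whose series are even. We normalise $f_-f_+'-f_-'f_+=1$ and write $f=(f_-,f_+)^t$. The monodromy is irreducible, because the commutator of its generators has trace $2\cos2\pi m\ne2$.

\begin{proposition}\label{prop:spec}
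\begin{enumerate}
\item[(i)] If $v\in\cH$, and $\cL v$ and $\bar\cL v$ are square integrable on $E^*$, then $v\in\cD$.
\item[(ii)] For $v,v'\in\cD$ we have $\int(\cL v)v'\,\dd\mu=\int v\,\cL v'\,\dd\mu$, and likewise for $\bar\cL$.
\item[(iii)] The classical solutions form an orthogonal basis of $\cH$. The expansion of any $v\in\cD$ converges unconditionally in $\cD$.
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{1. The domain.} Let $v\in\cH$ and $\cL v\in L^2$. By ellipticity, $v$ is locally in $H^2$ on $E^*$. Let $\chi$ be a radial cutoff equal to $1$ near $0$, and write $z=re^{i\varphi}$. The operator $z^2\partial^2-m(m+1)$ multiplies $r^\varkappa e^{in\varphi}$ by
\[
\tfrac14(\varkappa+n+2m)(\varkappa+n-2m-2).
\]
For even $n$, the modulus of this multiplier is comparable to $1+|\varkappa|^2+n^2$ on the lines $\operatorname{Re}\varkappa=\pm1$. Its only zeros between them are $(\varkappa,n)=(-2m,0)$ and $(2m,2)$. Expand $\chi v$ in Fourier modes, take the Mellin transform in $r$, and move the inversion contour from $\operatorname{Re}\varkappa=-1$ to $\operatorname{Re}\varkappa=1$. By Plancherel's theorem the new integral lies in $\cV$. The two residues give
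\begin{equation}\label{eq:max}
v\in\cD\oplus\C v_1,\qquad v_1=\chi\,z^{m+1}\bar z^{m-1}.
\end{equation}
If also $\bar\cL v\in L^2$, then $v\in\cD\oplus\C\bar v_1$. Since $v_1$ and $\bar v_1$ are independent modulo $\cD$, (i) follows.

\textbf{2. Normality.} Take $\lambda=0$. The even test functions on $E^*$, together with $v_0=\chi|f_-|^2$, span a dense subspace of $\cD$, which $\cL$ and $\bar\cL$ map to test functions. Integration by parts on this subspace gives (ii). Since $\cL$ and $\bar\cL$ commute on $E^*$, it also gives $\|\cL v\|=\|\bar\cL v\|$. Both identities extend to $\cD$ by density.

The identity in (ii) fails for the pair $v_0,v_1$, because the boundary term $\oint(v_0\partial v_1-v_1\partial v_0)\dd\bar z$ tends to a nonzero multiple of $2m+1$. By \eqref{eq:max}, the operators $\cL$ and $\bar\cL$ with domain $\cD$ are therefore adjoint to each other. Thus $\cL$ is normal, and its graph norm is equivalent to the norm of $\cD$. As the domain embeds compactly, $\cL$ has an orthogonal eigenbasis. This basis is also orthogonal and complete for the graph norm.

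\textbf{3. The eigenfunctions.} An eigenfunction satisfies both $\cL v=\lambda v$ and $\bar\cL v=\bar\lambda v$, and so does a classical solution. Any such function equals $f^*Hf$ for a constant matrix $H$ preserved by the monodromy. By irreducibility, $H$ is invertible and unique up to scale, so it can be taken Hermitian. The monodromy around $0$ forces it to be diagonal. Hence $v$ is a multiple of
\begin{equation}\label{eq:psi0}
\psi_0=|f_-|^2+c_\psi|f_+|^2,\qquad c_\psi\in\mathbb R\setminus\{0\},\qquad \psi_0\,\partial\pb\psi_0-|\partial\psi_0|^2=c_\psi .
\end{equation}
This function lies in $\cD$, and $\psi=(2\pi N)^{2m}\psi_0$ is a classical solution.
\end{proof}

\section{The non-chiral tau function}\label{sec:tau}

In this section we attach to a monodromy representation a single-valued solution of the equations adjoint to \eqref{eq:BPZ}. The main point is to normalise it so that it is holomorphic in the monodromy and has trivial connection constants.

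\subsection{Lax frames}

Let $\cM$ be the variety of conjugacy classes of representations $\rho:\pi_1(E^*)\to SL_2(\C)$ with boundary trace $2\cos2\pi m$. It is a smooth connected surface, the Fricke cubic. We fix a lift of a punctured neighbourhood of $0$, and choose $\rho$ so that the monodromy there is $e^{-2\pi im\sigma_3}$. This determines $\rho$ up to diagonal conjugation. The representation $\rho'=(\rho^*)^{-1}$ is normalised in the same way.

A \emph{frame of type} $s\in[0,1]$ is a smooth map $Y$ from the universal cover of $E^*$ to $SL_2(\C)$ such that $Y(\gamma z)=\rho(\gamma)Y(z)$ and, near the puncture,
\begin{equation}\label{eq:type}
Y=\bar u^{m\sigma_3}|u|^{-2sm\sigma_3}h(z),\qquad h\text{ smooth at }0,\quad h(0)=1 .
\end{equation}
The map $Y\mapsto(Y^*)^{-1}$ exchanges $\rho$ with $\rho'$ and $s$ with $1-s$. A \emph{Lax frame} is a frame of type $1$ such that
\[
Y^{-1}\dd Y=J\,\dd z+A\,\dd\bar z,\qquad A=\pi\bQ/T,\quad\bQ\text{ constant}.
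\]
Flatness gives $\pb J=[J,A]$. Hence $p=\frac12\tr(J\bQ)$ is elliptic with at most a simple pole, and so is constant.

For any frame of type $1$, the operator $\pb+Y^{-1}\pb Y$ is smooth on $E$. It defines a holomorphic bundle $V$ that depends only on $(\rho,\tau)$. We call $(\rho,\tau)$ \emph{generic} if $V$ is a sum of two non-isomorphic line bundles of degree zero.

We use the standard Lax pair \cite{Taka,DDG}, in the normalisation
\begin{equation}\label{eq:Lax}
\begin{aligned}
Y_0^{-1}\partial Y_0&=L_z=\begin{pmatrix}P&m\,\sx(-2Q,z)\\ m\,\sx(2Q,z)&-P\end{pmatrix},\\
2\pi i\,Y_0^{-1}\partial_\tau Y_0&=L_\tau=-m\begin{pmatrix}0&\sy(-2Q,z)\\ \sy(2Q,z)&0\end{pmatrix},
\end{aligned}
\end{equation}
where $\sx(\xi,z)=\frac{\theta_1(z-\xi)\theta_1'(0)}{\theta_1(z)\theta_1(\xi)}$ and $\sy=\partial_\xi\sx$. It is compatible, with constant monodromy, when
\begin{equation}\label{eq:CM}
2\pi i\,\dot Q=P,\qquad2\pi i\,\dot P=[L_z,L_\tau]_{11}=m^2\wp'(2Q).
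\end{equation}

\begin{lemma}\label{lem:frames}
\begin{enumerate}
\item[(i)] The non-generic pairs form a proper analytic subset of $\cM\times\HH$.
\item[(ii)] A generic pair has a Lax frame, unique up to $Y\mapsto Ye_\omega^{\bQ/Q}$ with $\omega\in\Lambda$. It has the form
\begin{equation}\label{eq:YY0}
Y=Y_0\,e^{-2\pi ix_2Q\sigma_3}G^{-1},\qquad\bQ=Q\,G\sigma_3G^{-1},\qquad G=\frac{e^{b\sigma_3}}{\sqrt2}\begin{pmatrix}1&1\\-1&1\end{pmatrix},
\end{equation}
where $Y_0^{-1}\partial Y_0=L_z$. It remains a Lax frame for $\rho$ under the evolution \eqref{eq:Lax}, \eqref{eq:CM} if $2\pi i\,\dot b=m\wp(2Q)$.
\item[(iii)] If $(\rho,\tau)$ is generic, or if $\bQ$ is nilpotent, a Lax frame extends to a smooth family of Lax frames for all nearby pairs, holomorphic in $\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The bundle $V$ has trivial determinant and carries an irreducible logarithmic connection. The second fundamental form of a line subbundle of degree $d$ is a nonzero section of a bundle of degree $1-2d$. So $d\le0$, and $V$ is semistable. By Atiyah's classification, the pair is then non-generic exactly when a twist of $V$ by one of the four $2$-torsion line bundles has a section. This is an analytic condition. Any $L_z$ with $2Q\notin\Lambda$ gives a generic pair.

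(ii) A splitting of $V$ gives a frame with constant diagonal $\bQ$, and a constant right factor restores $h(0)=1$. The eigenvalues $\pm Q$ are determined modulo $\Lambda$, and the automorphisms of $V$ are diagonal. This gives the uniqueness statement. The matrix $Y_0$ defined by \eqref{eq:YY0} is holomorphic. Its quasi-periodicity and its exponents force $Y_0^{-1}\partial Y_0=L_z$ after a diagonal gauge transformation. The residue of $L_z$ is $-m\sigma_1$, so $G\sigma_1=\sigma_3G$, which gives the form of $G$. Finally, $Y_0\sim u^{-m\sigma_3}G$ persists in $\tau$ if $L_\tau|_{z=0}=(2m\eta_1+2\pi i\dot b)\sigma_1$, and $\sy(\xi,0)=-\wp(\xi)-2\eta_1$.

(iii) Extend $Y$ to a family of frames of type $1$ by a partition of unity. We seek $\xi:E\to\mathfrak{sl}_2$ of mean zero such that $(Ye^\xi)^{-1}\pb(Ye^\xi)$ has no nonconstant Fourier modes. On the mode $e_\omega$, $\omega\ne0$, the linearisation $\pb+\operatorname{ad}A$ has eigenvalues $\pi\omega/T$ and $\pi(\omega\pm2Q)/T$. None of them vanishes. The implicit function theorem and elliptic regularity give $\xi$, and $Ye^\xi e^{-\xi(0)}$ is the required family.
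\end{proof}

\subsection{The Wess--Zumino term}

Let $\Yt$ and $Y$ be frames for $\rho$ of types $0$ and $1$. Join them by a piecewise smooth path $\bY_t$ of frames, of types $s(t)$, and set
\[
W(\Yt,Y)=\int_{[0,1]\times E^*}\Omega(\bY),\qquad\Omega(\bY)=\frac1{12\pi}\tr(a\wedge a\wedge a),\qquad a=\bY^{-1}\dd\bY ,
\]
with orientation $\dd t\wedge\dd x_1\wedge\dd x_2$. The singular factor in \eqref{eq:type} is abelian, so it enters $\Omega$ at most linearly. Hence $\Omega=O(1/|z|)$ and the integral converges. We use the standard identities
\begin{align}
\Omega(\bY g)&=\Omega(\bY)+\Omega(g)-\tfrac1{4\pi}\dd\tr(a\wedge\dd g\,g^{-1}),\label{eq:PW}\\
\delta\Omega(\bY)&=\tfrac1{4\pi}\dd\tr(\bY^{-1}\delta\bY\,a\wedge a).\label{eq:var}
\end{align}
On the cylinder $|z|=r$, the $t$-component and the angular component of $a$ are $O(\log r)$, and they are diagonal up to $O(r\log r)$. Therefore the puncture contributes no boundary term in \eqref{eq:PW} when $g$ is smooth with $g(0)=1$, nor in \eqref{eq:var} when $\bY^{-1}\delta\bY$ is bounded.

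A reference path $\bY^0_s$ is obtained by making $h=1$ near $0$ in $\Yt$, and multiplying on the right by $\exp(-2sm\chi\log|u|\,\sigma_3)$. Every path has the form $\bY^0_{s(t)}g_t$, with $g_t:E\to SL_2(\C)$ and $g_t(0)=1$. Paths with given ends exist because $SL_2(\C)$ is $2$-connected. By \eqref{eq:PW}, the choice of path affects $W$ only through a period of $\Omega$, and these lie in $2\pi\Z$. Thus $e^{iW}$ is well defined. If $g(0)=1$ and $g$ takes values in a circle subgroup or a unipotent subgroup, it has a null-homotopy on which $\Omega$ vanishes. Then \eqref{eq:PW} gives
\begin{equation}\label{eq:shift}
W(\Yt,Yg)=W(\Yt,Y)-\frac1{4\pi}\int_E\tr(Y^{-1}\dd Y\wedge\dd g\,g^{-1}).
\end{equation}

Now let $(\rho,\tau)$ and $(\rho',\tau)$ be generic, with Lax frames $Y$ and $Y'$. Primes on $P,Q,\bQ,p$ refer to $Y'$. Put $\Yt=(Y'^*)^{-1}$ and define
\begin{equation}\label{eq:Z}
\cZ=\exp\big(iW(\Yt,Y)+PQ+\overline{P'Q'}\big).
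\end{equation}

\begin{proposition}\label{prop:Z}
Exchanging $Y$ and $Y'$ replaces $\cZ$ by $\bar\cZ$. At fixed $\rho$,
\[
2\pi i\,\partial_\tau\log\cZ=P^2-m^2\wp(2Q).
\]
\end{proposition}

Thus $\cZ=|\eta|^{-4m^2}\mathcal T\,\overline{\mathcal T'}$, where $\mathcal T$ and $\mathcal T'$ are the tau functions of \cite{DDG} for $\rho$ and $\rho'$, with a particular normalisation of their product.

\begin{proof}
The first claim follows from $\Omega((\bY^*)^{-1})=\overline{\Omega(\bY)}$ after reversing the path.

For the second, apply \eqref{eq:var} with $\delta=D$, noting that $D\log u$ is bounded. By \eqref{eq:YY0}, Lax frames are holomorphic in $\tau$ at fixed $(x_1,x_2)$, so $D\Yt=0$. Hence
\[
\partial_\tau W=-\frac i{2\pi}\int_E\tr\big(Y^{-1}DY\,[J,A]\big)\,\dd^2z .
\]
Let $\operatorname{Ad}$ denote conjugation by $Ge^{2\pi ix_2Q\sigma_3}$. Then $J=\operatorname{Ad}L_z-A$ and
\[
Y^{-1}DY=\operatorname{Ad}\Big(\frac{L_\tau}{2\pi i}+x_2L_z-2\pi ix_2\dot Q\sigma_3\Big)-\dot b\,\sigma_3 .
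\]
By \eqref{eq:CM}, the integrand equals
\[
\frac{Q}{2iT}\tr\big(L_\tau[L_z,\sigma_3]\big)-\dot b\,\tr(\sigma_3\pb J)=-\frac{2\pi}TQ\dot P-\dot b\,\tr(\sigma_3\pb J).
\]
Since $J=-m\sigma_3/z+O(1)$, Stokes' theorem gives $\int_{E^*}\pb J\,\dd^2z=\pi m\sigma_3$. So $\partial_\tau W=i(Q\dot P+m\dot b)$, and $\partial_\tau\log\cZ=P\dot Q-m\dot b$, as claimed.
\end{proof}

\subsection{Solutions of the $c=1$ equations}

Define the column vectors
\[
\varphi_\e=Ye^{2\pi ix_2\bQ}\,\vartheta_\e(z+2\bQ)\binom10=\frac{e^{-b}}{\sqrt2}\,Y_0\binom{\vartheta_\e(z+2Q)}{\vartheta_\e(z-2Q)},
\]
define $\varphi'_\e$ from $Y'$ in the same way, and put
\begin{equation}\label{eq:Phi}
\Phi_\rho=\cZ\,\sqrt T\,e^{-\pi Tx_2^2}\sum_{\e=0,1}\varphi_\e'^*\varphi_\e .
\end{equation}
We need a second form of this definition. By \eqref{eq:Poisson}, the function
\[
\Theta(z,z')=\sqrt T\,e^{\pi(z-\bar z')^2/4T}\sum_\e\vartheta_\e(z)\overline{\vartheta_\e(z')}
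\]
is the polarisation of $\Theta(z)$. It is therefore invariant under simultaneous lattice translations and modular transformations. Expand
\[
e^{2\pi Q\bar Q'/T}\,\Theta(z+2Q,z+2Q')=\sum_{j,l\ge0}c_{jl}(z)\,Q^j\bar Q'^{\,l}.
\]
Since $PQ=p+\pi Q^2/T$, we obtain
\begin{equation}\label{eq:Phi2}
\Phi_\rho=e^{iW+p+\bar p'}\sum_{j,l}c_{jl}(z)\big[(\bQ'^*)^l\,Y'^*Y\,\bQ^j\big]_{11}.
\end{equation}
This expression is single-valued on $E^*$. It makes sense for any two Lax frames, generic or not. In the families of Lemma \ref{lem:frames}(iii), it is continuous with values in $L^2$ and holomorphic in $\rho$, because $Y$, $\Yt$ and a path between them can be taken holomorphic in $\rho$.

\begin{proposition}\label{prop:Phi}
Let $(\rho,\tau)$ and $(\rho',\tau)$ be generic.
\begin{enumerate}
\item[(i)] $\Phi_\rho$ depends only on $\tau$ and the class of $\rho$. It is invariant under the simultaneous action of $SL(2,\Z)$ on $z$, $\tau$ and $\rho$.
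\item[(ii)] $(\cL-2\pi iD)\Phi_\rho=0$ and $(\bar\cL+2\pi i\bar D)\Phi_\rho=0$.
\item[(iii)] The even part of $\Phi_\rho$ lies in $\cD$, and $\tau\mapsto\Phi_\rho$ is $C^1$ with values in $L^2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Exchanging $Y$ and $Y'$ conjugates $\Phi_\rho$. So in (i) it suffices to vary the choice of $Y$, and in (ii) it suffices to prove the first equation.

\textbf{1. Invariance.} We have $\frac12\tr(Y^{-1}\dd Y\,\bQ/Q)=P\,\dd x_1+(P\tau-2\pi iQ)\,\dd x_2$. By \eqref{eq:shift}, the change $Y\mapsto Ye_\omega^{\bQ/Q}$ acts as follows:
\[
\begin{array}{c|c|c|c}
\omega&(P,Q)\text{ becomes}&\text{factor in }\varphi_\e&\text{change of }iW\\\hline
1&(P,\,Q+1)&1&-P\\
\tau&(P+2\pi i,\,Q+\tau)&e^{-2\pi i\tau-4\pi iQ}&2\pi iQ-P\tau
\end{array}
\]
In both cases $e^{iW+PQ}\varphi_\e$ is unchanged. A diagonal conjugation of $\rho$ conjugates the matrix in \eqref{eq:Phi2} and preserves its $11$ entry. A change of the phase of $u$ multiplies both frames on the left by one unitary matrix, which has no effect.

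A modular transformation changes $u$ by a phase. It therefore takes Lax frames to Lax frames, with $\bQ\mapsto\bQ/(c\tau+d)$ and $J\mapsto(c\tau+d)J$. It preserves $W$, $p$ and $Q\bar Q'/T$, so it preserves \eqref{eq:Phi2}.

\textbf{2. The equation.} With $\sx=\sx(\xi,z)$ and $\sy=\sy(\xi,z)$, we claim that
\begin{equation}\label{eq:theta}
(\partial\sx+\sy)\,\vartheta_\e(z+\xi)+2\sx\,\vartheta_\e'(z+\xi)=\big(\wp(z)-\wp(\xi)\big)\,\vartheta_\e(z-\xi).
\end{equation}
Both sides have polar part $\vartheta_\e(\xi)/z^2-\vartheta_\e'(\xi)/z$. Under $z\mapsto z+\tau$ we have
\[
\sx\mapsto e^{2\pi i\xi}\sx,\qquad\sy\mapsto e^{2\pi i\xi}(\sy+2\pi i\sx),\qquad\vartheta_\e(z)\mapsto e^{-\pi i\tau/2-\pi iz}\vartheta_{1-\e}(z).
\]
So the differences of the two sides, for $\e=0,1$, form a pair of entire functions with the quasi-periodicity of $\vartheta_\e(z-\xi)$. Such a pair is a constant multiple of $\vartheta_\e(z-\xi)$. It vanishes at $z=\xi$, since $\sx(\xi,\xi)\equiv0$. This proves \eqref{eq:theta}.

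Let $v=(\vartheta_\e(z+2Q),\vartheta_\e(z-2Q))^t$. Then
\[
Y_0^{-1}(\partial^2-2\pi i\partial_\tau)(Y_0v)=(L_z^2+\partial L_z-L_\tau)v+2L_z\partial v+\partial^2v-2\pi i\,\partial_\tau v .
\]
Here $L_z^2=P^2+m^2(\wp(z)-\wp(2Q))$ and $2\pi i\,\partial_\tau v=\partial^2v+2P\sigma_3\partial v$. By \eqref{eq:theta} with $\xi=\mp2Q$, the right side equals $\big(P^2+m(m+1)(\wp(z)-\wp(2Q))\big)v$. Including the factor $e^{-b}$, we get
\[
(\cL-2\pi i\partial_\tau)\varphi_\e=\big(P^2-m^2\wp(2Q)\big)\varphi_\e .
\]
Since $\varphi_\e'^*$ is antiholomorphic in $(z,\tau)$, Proposition \ref{prop:Z} shows that $\cL-2\pi i\partial_\tau$ annihilates $\cZ\varphi_\e'^*\varphi_\e$. Finally, $(\cL-2\pi iD)\circ\sqrt Te^{-\pi Tx_2^2}=\sqrt Te^{-\pi Tx_2^2}\circ(\cL-2\pi i\partial_\tau)$.

\textbf{3. Regularity.} The vector $u^{m\sigma_3}\varphi_\e$ is holomorphic at $0$. Its second component vanishes there, because $\vartheta_\e$ is even and so $\vartheta_\e(2\bQ)$ is scalar. Hence $\Phi_\rho=|u|^{-2m}F_1+|u|^{2+2m}F_2$ near $0$, with $F_1,F_2$ smooth in $(x_1,x_2,\tau)$. This gives (iii).
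\end{proof}

\section{The tau function at a classical solution}\label{sec:oper}

We now evaluate \eqref{eq:Phi2} at the monodromy of a classical solution. The following lemma, a variant of the Euler class computation in \cite{Gol87}, fixes a sign.

\begin{lemma}\label{lem:nodal}
For every classical solution, $\int_E\delta(\psi)\,\partial\pb\psi\,\dd^2z=0$.
\end{lemma}

\begin{proof}
Assume that $\psi$ has zeros, so that $c_\psi<0$. Let $n$ be the Euler characteristic of $\{\psi\le0\}$. On the zero set $\partial^2\psi=0$, so the Hessian of $\psi$ is scalar there. The curvature of the zero set is therefore $\Delta\psi/2|\nabla\psi|$, and by Gauss--Bonnet the integral equals $\pi n$. We show that $n=0$.

The map $F=\sqrt{-c_\psi}\,f_+/f_-$ is a local biholomorphism, equivariant under a subgroup of $PSU(1,1)$. Define $\widehat F=F$ where $\psi\ge0$, and $\widehat F=1/\bar F$ where $\psi\le0$. Near each nodal curve, $\widehat F$ is invariant under the reflection $F^{-1}(1/\bar F)$. Foliate a thin collar by arcs invariant under this reflection, and replace $\widehat F$ on each arc by its common value at the two ends. We obtain an equivariant map to the hyperbolic disc, which sends each lift of the puncture to the fixed point of its monodromy.

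The signed area $\mathcal A$ of this map is the hyperbolic area of the positive side of the collars minus that of the negative side. Apply Gauss--Bonnet to both sides. Their Euler characteristics are $-n$ and $n$, the cone angle is $2\pi(1+2m)$, and the boundary terms agree by reflection. Hence $\mathcal A=4\pi(n-m)$.

On the other hand, cut $E$ into two triangles with vertices at $0$, and straighten the map by a geodesic homotopy. This preserves $\mathcal A$, so $|\mathcal A|\le2\pi$. Thus $|n-m|\le\frac12$, and $n=0$.
\end{proof}

We will use the doubly periodic function
\[
\zeta(z)=\partial\log k^2=\frac{\theta_1'(z)}{\theta_1(z)}+2\pi ix_2 .
\]
It is odd, $\zeta-1/z$ is smooth at $0$, and $\pb\zeta=-\pi/T$ on $E^*$. Given a classical solution, with $f$ and $H=\operatorname{diag}(1,c_\psi)$ as in \eqref{eq:psi0}, put
\begin{equation}\label{eq:operframe}
Y=\big(f,\ \partial f+m\zeta f\big),\qquad Y'=HYH^{-1}.
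\end{equation}
The expansions of $f_\pm$ show that $u^{m\sigma_3}Y$ is smooth and equals $1$ at $0$. So $Y$ is a Lax frame for the monodromy $\rho$ of $f$, with nilpotent $\bQ=-mE_{12}$, where $E_{ij}$ are the matrix units. Since $\rho^*H\rho=H$, the matrix $Y'$ is a Lax frame for $\rho'$.

\begin{proposition}\label{prop:oper}
For the frames \eqref{eq:operframe},
\[
\Phi_\rho=(2\pi N)^{-2m(m+1)}\,e^{-S[\psi]}\;\Theta\,\psi .
\]
\end{proposition}

\begin{proof}
We have $J_{21}=1$, so $p=p'=-m/2$. Both $\bQ$ and $\bQ'$ have zero first column, and $g=\Yt^{-1}Y$ has $g_{11}=\psi_0$. By \eqref{eq:Phi2}, $\Phi_\rho=e^{iW-m}\Theta\psi_0$. It remains to prove that, modulo $2\pi i$,
\begin{equation}\label{eq:Wgoal}
-iW=-m+S[\psi]+2m^2\log(2\pi N).
\end{equation}
Write $a=Y^{-1}\dd Y$ and $\tilde a=\Yt^{-1}\dd\Yt$. Then $a_{21}=\dd z$, the entry $\tilde a_{12}$ is a constant multiple of $\dd\bar z$, and $(\Yt^{-1}\dd Y)_{11}=\partial\psi_0\,\dd z$.

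\textbf{1. Modification of the frames.} Since $\det g=1$, the entry $g_{12}$ does not vanish near the zero set of $\psi$. Let $\chi$ be a cutoff supported there, equal to $1$ near that set. For $\delta>0$, multiply $Y$ on the right by $1+i\delta\chi g_{12}^{-1}E_{21}$. By \eqref{eq:shift}, $W$ changes by $O(\delta)$. Now
\[
g_{11}=\psi_0+i\delta\chi,\qquad(\Yt^{-1}\dd Y)_{11}=\partial\psi_0\,\dd z+\delta\,\beta,
\]
where $\beta$ is a fixed smooth form supported with $\chi$.

Next, in both frames, cut off $\log h$ on the annulus $r/2<|u|<r$, so that $h=1$ inside it. We still have $h=1+O(r)$ and $\dd h=O(1)$ there. By \eqref{eq:PW}, $W$ changes by $O(r)$. Put $\nu=\min(1,2+4m)>0$. On the annulus $g=h'^*|u|^{-2m\sigma_3}h$, which gives
\begin{equation}\label{eq:est}
g_{11}=|u|^{-2m}\big(1+O(r^\nu)\big),\qquad\frac{g_{12}}{g_{11}},\ \frac{g_{21}}{g_{11}}=O(r^{\nu-1}),\qquad\dd\frac{g_{12}}{g_{11}}=O(r^{\nu-2}).
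\end{equation}
Also $a=-m\sigma_3\,\dd z/z+O(1)$, so $\dd a=-a\wedge a=O(1/r)$, and likewise $\dd\tilde a=O(1/r)$. For small $r$, the principal branch of $\log g_{11}$ is smooth on $E^*$.

\textbf{2. Gauss decomposition.} Write
\[
g=e^{(g_{21}/g_{11})E_{21}}\;e^{\sigma_3\log g_{11}}\;e^{(g_{12}/g_{11})E_{12}},
\]
and join $\Yt$ to $Y=\Yt g$ by switching on the three exponents in turn. This is a path of frames, since $g=|u|^{-2m\sigma_3}$ near $0$. By \eqref{eq:PW}, a segment $Y_1e^{tFB}$, with $F$ a function and $B$ a constant matrix, contributes $-\frac1{4\pi}\int_EF\,\dd\tr(Y_1^{-1}\dd Y_1\,B)$. Either end of the segment may be used for $Y_1$ in this integral. Therefore
\begin{equation}\label{eq:Gauss}
W=-\frac1{4\pi}\int_E\frac{g_{21}\,\dd\tilde a_{12}+g_{12}\,\dd a_{21}}{g_{11}}-\frac1{2\pi}\int_E\log g_{11}\;\dd\varpi,
\end{equation}
where $\varpi=a_{11}+a_{21}g_{12}/g_{11}=(\Yt^{-1}\dd Y)_{11}/g_{11}$.

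\textbf{3. The limit.} Both integrands vanish for $|u|<r/2$. By \eqref{eq:est}, the annulus contributes $O(r^\nu\log r)$. On $|u|>r$, the first integrand is $O(\delta/|g_{11}|)$ and is supported with $\chi$, so it contributes $O(\delta\log\delta)$. Stokes' theorem applied to the second gives
\[
2\pi W=\oint_{|u|=r}(1+\log g_{11})\,\varpi+\int_{|u|>r}\frac{\dd(g_{11}\varpi)}{g_{11}}+o(1).
\]
The contour integral is $-2\pi im(1-2m\log r)+o(1)$, and $\dd(g_{11}\varpi)=2i\,\partial\pb\psi_0\,\dd^2z+\delta\,\dd\beta$. Letting $\delta\to0$, we find
\[
-iW=-m+2m^2\log r+\frac1\pi\int_{|u|>r}\frac{\partial\pb\psi_0}{\psi_0+i0}\,\dd^2z+o(1).
\]
By Lemma \ref{lem:nodal}, the last integral equals its principal value. Since $|u|=2\pi N|z|/\sqrt T$, letting $r\to0$ gives \eqref{eq:Wgoal}.
\end{proof}

\section{Modular invariant solutions at $c=25$}\label{sec:rigid}

We use one result on the dynamics of the modular group. The classes of $SU(2)$ representations form a totally real $2$-sphere in $\cM$. By Goldman's theorem \cite{Gol97}, $SL(2,\Z)$ acts ergodically on this sphere with respect to its symplectic area.

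\begin{proof}[Proof of Theorem \ref{thm:rigid}]
\textbf{1. Regularity.} Let $v$ be a test function on the punctured real torus. The function $\int\Psi\,\cL v\,\dd\mu$ is continuous in $\tau$ and equals $-2\pi i\,\partial_\tau\int\Psi v\,\dd\mu$. By the Lipschitz condition it is bounded by $C\|v\|$. Thus $\cL\Psi\in L^2$ for every $\tau$, and likewise $\bar\cL\Psi\in L^2$. By Proposition \ref{prop:spec}(i), $\Psi\in\cD$.

\textbf{2. Independence of the modulus.} When $(\rho,\tau)$ and $(\rho',\tau)$ are generic, put
\[
K(\rho,\tau)=\int_E\Psi\,\Phi_\rho\,\dd\mu .
\]
Only the even part of $\Phi_\rho$ contributes. By Propositions \ref{prop:spec}(ii) and \ref{prop:Phi}, $K$ is locally Lipschitz in $\tau$, and almost everywhere
\[
2\pi i\,\partial_\tau K=\int_E\big(\Psi\,\cL\Phi_\rho-\Phi_\rho\,\cL\Psi\big)\,\dd\mu=0 .
\]
In the same way $\partial_{\bar\tau}K=0$. Let $\cM^\circ$ be the set of $\rho$ such that each of $\rho$ and $\rho'$ is generic for some $\tau$. By Lemma \ref{lem:frames}(i), it is the complement of a proper analytic subset. For $\rho\in\cM^\circ$ the excluded values of $\tau$ are discrete, so $K$ does not depend on $\tau$.

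\textbf{3. Independence of the monodromy.} The function $K$ is holomorphic on the connected manifold $\cM^\circ$. It is invariant under $SL(2,\Z)$, by the modular invariance of $\Psi$ and Proposition \ref{prop:Phi}(i). The set $\cM^\circ$ meets the $SU(2)$ sphere in an open set of full measure. By ergodicity and continuity, $K$ is constant there. Since the sphere is totally real, $K$ is constant on $\cM^\circ$.

\textbf{4. The coefficients.} Let $\psi$ be a classical solution. By Lemma \ref{lem:frames}(i) and (iii), the frames \eqref{eq:operframe} are limits of Lax frames for generic pairs. So $\int\Psi\Phi_\rho\,\dd\mu=K$ holds for them too, and Proposition \ref{prop:oper} gives
\begin{equation}\label{eq:coef}
\int_E\Theta\,\Psi\,\psi\,\dd\mu=K\,(2\pi N)^{2m(m+1)}\,e^{S[\psi]} .
\end{equation}
Since $\Theta\Psi\in\cD$, Proposition \ref{prop:spec}(iii) yields \eqref{eq:rigid} with $C=(2\pi)^{2m(m+1)}K$. By \eqref{eq:Sob}, the series multiplied by $k^{2m}$ converges unconditionally in $C(E)$, and hence absolutely at each point.
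\end{proof}

\section{Critical chaos and the Liouville correlator}\label{sec:gmc}

It remains to show that \eqref{eq:corr} provides a solution of \eqref{eq:BPZ}. We use the following known properties of $M$.
\begin{enumerate}
\item[(a)] The limit defining $M$ exists in probability for the weak topology. It does not depend on the mollifier and has no atoms \cite{JSW}, \cite[Section 2]{Pow}.
\item[(b)] The mass of a disc $B_r$ has finite moments of every order $q<1$, and $\EE M(B_r)^q\le Cr^{4q-2q^2}$ for $0<q<1$ \cite[Corollaries 6 and 7]{DRSV}.
\end{enumerate}
The bounds in (b) are stated in \cite{DRSV} for $\star$-scale invariant kernels. Kahane's convexity inequality transfers them to our kernel, locally uniformly in $\tau$. Define
\[
Z(z)=\int_Ek(w)^{4m-2}\,k(w-z)^2\,M(\dd w),\qquad U(z,\tau)=\EE\,Z(z)^m .
\]

\begin{proposition}\label{prop:gmc}
The function $U$ is finite, positive and continuous in $z\in E$, and $\Psi=N^{2m}k^{-2m}U$ is a modular invariant solution of \eqref{eq:BPZ}.
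\end{proposition}

\begin{proof}
\textbf{1. Estimates.} Summing (b) over dyadic annuli shows that $\int k^{4m-2}\dd M$ has finite moments of order $0<q<\min(1,1+2m)$. Locally in $z$, the variable $Z(z)$ is bounded below by a multiple of the mass of a fixed disc, so it has all negative moments. Hence $U$ is finite, positive and continuous. It is modular invariant by (a).

Let $\pi_z$ be the probability measure $Z^{-1}k(w)^{4m-2}k(w-z)^2M(\dd w)$. For $z\ne0$ and small $r$, let $A_r$ be the annulus $r/2<|w-z|\le r$. H\"older's inequality and (b) with $q=\frac34$ give
\[
\EE\big[Z^m\pi_z(A_r)\big]\le\EE\big[Z^m\pi_z(A_r)^{2/3}\big]\le Cr^{4/3}\,\EE\big[Z^{m-2/3}M(A_r)^{2/3}\big]\le Cr^3 .
\]
Consequently, locally uniformly in $z\ne0$ and $\tau$,
\begin{equation}\label{eq:dom}
\EE\Big[Z^m\int k(w-z)^{-2}\,\pi_z(\dd w)\Big]<\infty .
\end{equation}
For functions $F(w)$ and $F(w,w')$, write
\[
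[F]_1=m\,\EE\Big[Z^m\!\int F\,\dd\pi_z\Big],\qquad[F]_2=m(m-1)\,\EE\Big[Z^m\!\iint F\,\dd\pi_z\,\dd\pi_z\Big].
\]
The function $\kappa=\zeta^2-\wp$ is even and bounded. With $e=2\eta_1-\pi/T$, the heat equation for $\theta_1$ gives
\begin{equation}\label{eq:ids}
\partial\zeta=-\wp-e,\qquad4\pi iD\log k^2=\kappa,\qquad4\pi iD\log N=-e .
\end{equation}
Differentiating $Z^m$ and using \eqref{eq:dom}, we obtain, as distributions on $E^*$,
\begin{equation}\label{eq:dz}
\partial U=-[\zeta(w-z)]_1,\qquad\partial^2U=[\kappa(w-z)-e]_1+[\zeta(w-z)\zeta(w'-z)]_2 .
\end{equation}

\textbf{2. Two Gaussian identities.} With $v(w)=\zeta(w-z)+\zeta(z)$, we claim that
\begin{align}
4\pi iDU&=[(2m-1)\kappa(w)+\kappa(w-z)]_1-[\kappa(w-w')]_2,\label{eq:dtau}\\
0&=\big[\partial v+v\big((2m-1)\zeta(w)+\zeta(w-z)\big)\big]_1-\big[(v(w)-v(w'))\,\zeta(w-w')\big]_2.\label{eq:Ward}
\end{align}
Suppose first that the field is smooth, and that its covariance $\Gamma$ and a smooth positive weight $R$ depend on a parameter. For $Z=\int R\,\dd M$, Gaussian interpolation gives
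\[
\delta\,\EE F(Z)=\EE\Big[F'(Z)\!\int\delta R\,\dd M\Big]+2\,\EE\Big[F''(Z)\!\iint\delta\Gamma\;R\,\dd M\;R\,\dd M\Big].
\]
Apply this to $X_\epsilon$, with $k^2$ replaced by $k^2+\epsilon'$ in the weight, and with $F\in C_c^2(0,\infty)$. Varying $\tau$ gives a regularised form of \eqref{eq:dtau}, which we integrate along segments in $\HH$. Changing the variable $w$ by the flow of a smooth vector field does not change $Z$. By complex linearity, this gives a regularised form of \eqref{eq:Ward} for every smooth $v$.

Take $v$ to vanish at $0$ and in a neighbourhood of $z$. Then $\delta R/R$ and $\delta\Gamma$ are bounded uniformly in $\epsilon$ and $\epsilon'$, because $\kappa$ is bounded and the gradient of the mollified covariance is $O(1/|w-w'|)$. Moreover $\delta\Gamma$ converges locally uniformly off the diagonal, and the diagonal is null for $M\otimes M$ by (a). By dominated convergence we may let $\epsilon\to0$, then $\epsilon'\to0$, and then $F(Z)\to Z^m$. This proves \eqref{eq:dtau}, and \eqref{eq:Ward} for such $v$.

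The stated $v$ vanishes at $0$ and has a simple pole at $z$. Cut it off on a shrinking disc around $z$. The two integrands in \eqref{eq:Ward} are then bounded by $Ck(w-z)^{-2}$ and $Ck(w-z)^{-1}k(w'-z)^{-1}$, uniformly in the cutoff. By \eqref{eq:dom} and Cauchy--Schwarz, we may pass to the limit.

By \eqref{eq:dtau}, $|DU|\le CU$. Since $k^{-2m}\in L^2$ and $D\log k$ is bounded, $\Psi$ is locally Lipschitz with values in $L^2$.

\textbf{3. The BPZ equation.} For $w_1+w_2+w_3=0$, the Frobenius--Stickelberger identity $(\sum\zeta(w_i))^2=\sum\wp(w_i)$ reads $2\sum_{i<j}\zeta(w_i)\zeta(w_j)=-\sum\kappa(w_i)$. It gives
\begin{align*}
v(w)\zeta(w)&=\zeta(z)\zeta(w-z)+\tfrac12\big(\kappa(w-z)+\kappa(z)+\kappa(w)\big),\\
(v(w)-v(w'))\,\zeta(w-w')&=-\zeta(w-z)\zeta(w'-z)+\tfrac12\big(\kappa(w-z)+\kappa(w'-z)+\kappa(w-w')\big).
\end{align*}
Substitute these in \eqref{eq:Ward}, and use $[\kappa(w-z)]_2=(m-1)[\kappa(w-z)]_1$. The total coefficient of $[\kappa(w-z)]_1$ is $\frac32$. Comparing with \eqref{eq:dz} and \eqref{eq:dtau}, we find
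\[
\Big(\partial^2+2\pi iD-2m\,\zeta\,\partial+m\big(m-\tfrac12\big)\kappa\Big)U=0 .
\]
By \eqref{eq:ids}, the substitution $U=N^{-2m}k^{2m}\Psi$ turns this into $(\cL+2\pi iD)\Psi=0$. The second equation in \eqref{eq:BPZ} follows because $\Psi$ is real.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By \eqref{eq:corr},
\[
\langle V_{1-2m}(0)V_{-1}(z)\rangle=N^{-2-2m(m+1)}\,k\,\Psi,\qquad\langle V_{-2m}(0)\rangle=N^{-1-2m(m+1)}\,U(0).
\]
Proposition \ref{prop:gmc} and Theorem \ref{thm:rigid} give \eqref{eq:two}. As $z\to0$ we have $k^{2m}\Psi\to N^{2m}U(0)$ and $k^{2m}\psi\to(2\pi N)^{2m}$, so uniform convergence gives \eqref{eq:one}. Its left side and all terms of its series are positive, so $C(m)>0$.
\end{proof}

In particular, the space of modular invariant solutions of \eqref{eq:BPZ} has dimension exactly one. Moreover $K\ne0$ for the Liouville solution. Whenever $(\rho,\tau)$ and $(\rho',\tau)$ are generic, the conservation law of Section \ref{sec:rigid} can therefore be read as a formula for the tau function:
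\begin{equation}\label{eq:tauint}
\frac1{\cZ}=\frac{(2\pi)^{2m(m+1)}}{C(m)}\,\sqrt T\int_E\Psi\;e^{-\pi Tx_2^2}\sum_\e\varphi_\e'^*\varphi_\e\;\dd\mu .
\end{equation}
The right side involves only the Liouville correlator and the solutions of the linear system at a single value of $\tau$.

\appendix
\section{The expansion around zero mass}\label{sec:zero}

The following checks are not used in the proofs. At $m=0$ we have $\Psi=1$, and the even eigenfunctions are $\psi=\operatorname{Re}e_\omega$. Their action is $S=-s_\omega$, where $s_\omega=\pi|\omega|^2/T$, and $\|\psi\|^2=\frac12$ for $\omega\ne0$. So \eqref{eq:rigid} reduces to the series \eqref{eq:NkTheta} for $\Theta$.

The first order in $m$, computed formally, is less obvious. The modular invariant solution of \eqref{eq:BPZ} and the positive classical solution are
\begin{align*}
\Psi&=1+m\Big(\text{const}+2\log N+\sum_{\omega\ne0}e^{s_\omega}E_1(s_\omega)\,e_\omega\Big)+O(m^2),\\
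\psi&=1+m\Big(2\log(2\pi N)+\sum_{\omega\ne0}\frac{e_\omega}{s_\omega}\Big)+O(m^2),
\end{align*}
where $E_1(s)=\int_s^\infty e^{-t}\dd t/t$, and $S[\psi]=m+O(m^2)$. Then \eqref{eq:coef} becomes
\[
\sum_{\omega\ne0}\Big(E_1(s_\omega)+\frac{e^{-s_\omega}}{s_\omega}\Big)=-2\log\big(\sqrt T\,|\eta|^2\big)+\text{const},
\]
which is Kronecker's first limit formula.

\end{document}
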